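\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Spectral Homogeneity of the Almost Mathieu Operator]{The Exact Criterion for Spectral Homogeneity of the Almost Mathieu Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all parameters for which the spectrum of the almost Mathieu operator is homogeneous in the sense of Carleson. For an irrational frequency with continued fraction denominators $q_n$ and a coupling $\lambda\neq0,\pm1$, homogeneity holds if and only if $(q_{n+1}/q_n)^2\min(|\lambda|,|\lambda|^{-1})^{q_n}$ is bounded. Otherwise the spectrum is not even uniformly perfect. This locates the exact range of validity of a conjecture of Simon, and it shows that the transition occurs at $|\log|\lambda||=2\beta(\alpha)$.
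\end{abstract}

\maketitle

\section{Introduction}

The almost Mathieu operator acts on $\ell^2(\Z)$ by
\[
(H_{\lambda,\alpha,\theta}u)_x=u_{x+1}+u_{x-1}+2\lambda\cos(\theta+2\pi x\alpha)u_x .
\]
We always take $\alpha$ irrational, so that the spectrum $\Sigma_{\lambda,\alpha}$ is independent of $\theta$. For $\lambda\ne0$ it is a Cantor set \cite{AJ} of Lebesgue measure $|4-4|\lambda||$; see \cite{AK} and the references there. It is therefore a large set when $|\lambda|\neq1$. Our subject is whether it is large near each of its points and at every scale.

\begin{defi}
A compact set $\Sigma\subseteq\R$ is \emph{homogeneous} \cite{Ca} if there are $\tau,\delta_0>0$ such that
\[
|\Sigma\cap(E-\delta,E+\delta)|\ge\tau\delta\quad\text{for all }E\in\Sigma,\ 0<\delta\le\delta_0 .
\]
It is \emph{uniformly perfect} if, for some $\tau,\delta_0>0$ and all such $E$ and $\delta$, there is $E'\in\Sigma$ with $\tau\delta\le|E'-E|\le\delta$.
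\end{defi}

Let $p_n/q_n$ be the continued fraction convergents of $\alpha$, and let
\[
\beta(\alpha)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}.
\]
Our main result is the following.

\begin{theorem}\label{t:main}
Let $\alpha$ be irrational and $\lambda\in\R\setminus\{0,\pm1\}$. The following are equivalent.
\begin{enumerate}[{\rm(i)}]
\item $\Sigma_{\lambda,\alpha}$ is homogeneous.
\item $\Sigma_{\lambda,\alpha}$ is uniformly perfect.
\item $\displaystyle\sup_n\,(q_{n+1}/q_n)^2\min(|\lambda|,|\lambda|^{-1})^{q_n}<\infty$.
\end{enumerate}
\end{theorem}

The spectrum is an interval for $\lambda=0$ and a null set for $|\lambda|=1$, so homogeneity is now decided for every coupling.

\begin{coro}\label{c:beta}
Let $\lambda\ne0,\pm1$. The spectrum is homogeneous if $|\log|\lambda||>2\beta(\alpha)$, and it is not homogeneous if $|\log|\lambda||<2\beta(\alpha)$. For each such $\lambda$, both behaviors occur among the frequencies with $|\log|\lambda||=2\beta(\alpha)$.
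\end{coro}

\begin{proof}
The first two claims are read off from (iii). For the third, put $\mu=\min(|\lambda|,|\lambda|^{-1})$ and define the partial quotients of $\alpha$ recursively, either by $a_{n+1}=\lceil\mu^{-q_n/2}\rceil$ or by $a_{n+1}=\lceil q_n\mu^{-q_n/2}\rceil$.
\end{proof}

\begin{coro}\label{c:holder}
Under condition {\rm(iii)}, and in particular when $|\log|\lambda||>2\beta(\alpha)$, the integrated density of states is H\"older continuous.
\end{coro}

\begin{proof}
We may take $0<\lambda<1$. The Lyapunov exponent $L$ is then the Green function of $\C\setminus\Sigma_{\lambda,\alpha}$; see Section~\ref{sec:floq}. By homogeneity and the maximum principle, the maximum of $L$ on a small disc centered on the spectrum drops by a fixed factor when the radius is halved. Thus $L(z)\le C\dist(z,\Sigma_{\lambda,\alpha})^\gamma$ near the spectrum for some $\gamma>0$. Jensen's formula turns this into the same bound for the density of states of an interval.
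\end{proof}

\noindent\textit{Remark.} Theorem~\ref{t:main} improves earlier work in both directions. Homogeneity was proved for Diophantine $\alpha$ and $|\lambda|\ne1$ by Leguil--You--Zhao--Zhou \cite{LYZZ}, and for $\beta(\alpha)<\infty$ at sufficiently weak coupling by Liu--Shi \cite{LS}. Related results for other quasi-periodic potentials are in \cite{DGL,DGSV}. Failure of homogeneity was proved for $|\log|\lambda||<\frac23\beta(\alpha)$ by Avila--Last--Shamis--Zhou \cite{ALSZ}. Corollary~\ref{c:holder} may be compared with the theorem of Han--Schlag \cite{HS}, which covers general analytic potentials and requires $\log|\lambda|>4\beta(\alpha)$ in the present case.
\bigskip

Homogeneity is the hypothesis of the inverse spectral theory of Sodin and Yuditskii \cite{SY}. Under it, every reflectionless Jacobi matrix with the given spectrum is almost periodic. It is therefore natural to test it on the basic almost periodic model. The following conjecture is recorded in \cite{ALSZ}.

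\begin{conj}[Simon]
$\Sigma_{\lambda,\alpha}$ is homogeneous whenever $\lambda\neq\pm1$.
\end{conj}

The paper \cite{ALSZ} disproved this and identified the band edges of the periodic approximants as the source of the failure. It left open for which parameters the conjecture is true, and Theorem~\ref{t:main} answers that question. The threshold $2\beta(\alpha)$ also governs localization at completely resonant phases, by work of Liu \cite{Liu25,Liu26}. We do not use those results.

Our strategy comes from the proof by Fillman and Lukic \cite{FL} that Pastur--Tkachenko potentials have homogeneous spectrum. They pass from one periodic approximant to the next. A lower bound on band lengths limits the \emph{number} of new gaps in a given interval, stability of band edges limits their \emph{size}, and the products of these two bounds are summable. The rational approximants of a quasi-periodic potential do not converge uniformly, so the scheme cannot be applied as it stands. We run it in the Marchenko--Ostrovskii comb instead. There the position of a gap is the value of the integrated density of states on it, and its size is the maximum of the Lyapunov exponent on it. In these coordinates, the gaps created at step $n$ have spacing at least of order $1/q_{n+1}$. At the steps that matter, their size is at most of order $|\lambda|^{q_n/2}/q_n$, for $|\lambda|<1$. The ratio of size to spacing is the square root of the quantity in (iii).

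Several other ingredients are borrowed. The Lagrange interpolation in Section~\ref{sec:labels} adapts the method of Jitomirskaya \cite{Ji,AJ} to complex phases. Lemma~\ref{l:coarse} uses the Cayley--Hamilton argument of Gordon \cite{Go}. The harmonic oscillator approximation at the edge of a rational band is familiar from the semiclassical analysis of Harper's equation; see Helffer--Sj\"ostrand \cite{HSj}. Lemma~\ref{l:comb} is in the spirit of the work of Jones--Marshall \cite{JM} on critical points of Green functions.

Section~\ref{sec:floq} collects what we need about duality and the periodic approximants. Section~\ref{sec:labels} gives a rough separation estimate for tall gaps that is valid at every step. Section~\ref{sec:edges} gives the sharp estimate at the steps where $q_{n+1}$ is exponentially large. Section~\ref{sec:comb} converts information about the comb into homogeneity, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{t:main}.

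\section{Aubry Duality and Floquet Theory}\label{sec:floq}

Since $\Sigma_{-\lambda,\alpha}=\Sigma_{\lambda,\alpha}=\lambda\Sigma_{1/\lambda,\alpha}$ for $\lambda>0$, we assume from now on that $0<\lambda<1$. We write $\Sigma=\Sigma_{\lambda,\alpha}$, $\vartheta=2\pi\alpha$, $p=p_n$, $q=q_n$ and $\eta=q\vartheta-2\pi p$. Recall that
\begin{equation}\label{eq:cf}
\frac{\pi}{q_{n+1}}<|\eta|<\frac{2\pi}{q_{n+1}},\qquad \dist(k\alpha,\Z)>\frac1{2q}\quad\text{for }0<|k|<q .
\end{equation}
Asymptotic notation refers to $n\to\infty$ and is uniform in the energy and the phase. Constants do not depend on $n$. We write $X=O^*(Y)$ if $|X|\le e^{o(q)}Y$.

Let $N$ be the integrated density of states of $H_{\lambda,\alpha,\theta}$, and let
\[
L(z)=\int\log|z-E|\,dN(E)
\]
be its Lyapunov exponent. The function $L$ is continuous on $\C$ and vanishes exactly on $\Sigma$ \cite{BJ}. A \emph{gap} is a component $G$ of $\R\setminus\Sigma$, including the two unbounded ones. Its \emph{position} $x_G\in[0,1]$ is the value of $N$ on $G$, and its \emph{height} is $h_G=\sup_GL\in(0,\infty]$. Distinct gaps have distinct positions. By continuity of $L$, only finitely many heights exceed any given positive number.

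We work with the dual operator
\[
(\widehat H_\varphi u)_x=\lambda(u_{x+1}+u_{x-1})+2\cos(\varphi+x\vartheta)u_x,\qquad\varphi\in\C .
\]
For real $\varphi$, it has spectrum $\Sigma$ and integrated density of states $N$ by Aubry duality \cite{AS}. A \emph{solution at} $(E,\varphi)$ is a sequence $u$ with $\widehat H_\varphi u=Eu$. Put
\[
B(\varphi)=\begin{pmatrix}E-2\cos\varphi&-\lambda\\ \lambda&0\end{pmatrix},\qquad
B_m(\varphi)=B(\varphi+(m-1)\vartheta)\cdots B(\varphi).
\]
The matrix $\lambda^{-m}B_m(\varphi)$ has determinant one and maps $(u_0,u_{-1})$ to $(u_m,u_{m-1})$. For real $E$, Avila's formula \cite[Appendix~A]{Av} gives
\begin{equation}\label{eq:avila}
\lim_{m\to\infty}\frac1{2\pi m}\int_0^{2\pi}\log\|B_m(\varphi+iy)\|\,d\varphi=\max(L(E),|y|).
\end{equation}
We also use the gap labeling theorem \cite{Jo} in the following form. For $E\in G$, the cocycle $\lambda^{-1}B$ is uniformly hyperbolic over the real phases. If its stable direction $\R/2\pi\Z\to\R\mathbb P^1$ has degree $k$, then $x_G\equiv\pm k\alpha\pmod 1$.

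\begin{lemma}\label{l:bounded}
For every $E\in\R$ there is a nonzero bounded solution at $(E,\varphi)$ for some $\varphi$ with $\Im\varphi=L(E)$.
\end{lemma}

\begin{proof}
Otherwise $\lambda^{-1}B$ has no bounded orbit over the circle $\Im\varphi=L(E)$, so it is uniformly hyperbolic there; see \cite{DFLY}. The left side of \eqref{eq:avila} is then affine in $y$ near $L(E)$ \cite{Av}. But the right side has a corner at $L(E)$.
\end{proof}

Let $P_{a,b}(E,\varphi)$ be the determinant of the restriction of $E-\widehat H_\varphi$ to $[a,b]$, with the value $1$ for an empty interval. It is the upper left entry of $B_{b-a+1}(\varphi+a\vartheta)$. If $u$ satisfies the eigenvalue equation on $[a,b]$ and $x\in[a,b]$, Cramer's rule gives
\begin{equation}\label{eq:poisson}
P_{a,b}\,u_x=\lambda^{x-a+1}P_{x+1,b}\,u_{a-1}+\lambda^{b+1-x}P_{a,x-1}\,u_{b+1}.
\end{equation}
A superscript $0$ will indicate that $\alpha$ has been replaced by $p/q$.

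\begin{lemma}\label{l:growth}
Suppose $E,\varphi\in\C$ satisfy $\dist(E,\Sigma)+|\Im\varphi|=o(1)$, and let $m\le2q$. Then $B_m$, $B_m^0$ and their derivatives of any fixed order in $(E,\varphi)$ are $O^*(1)$. Moreover, $B_m-B_m^0=O^*(|\eta|)$, and $P_{a,b}-P^0_{a,b}=O^*(|\eta|)$ if $b-a<2q$ and $|a|\le4q$.
\end{lemma}

\begin{proof}
Fix $\delta>0$ and $E_0\in\Sigma$. By \eqref{eq:avila} and unique ergodicity \cite{Fu}, there is $m_0$ with $\|B_{m_0}\|<e^{\delta m_0}$ at $E_0$ for all real $\varphi$. This inequality persists under small changes of $E$, $\Im\varphi$ and $\alpha$. Submultiplicativity and compactness of $\Sigma$ give $\|B_m\|,\|B_m^0\|\le C_\delta e^{\delta m}$ for all $m$, once $n$ is large. The derivatives are bounded by Cauchy's estimate on discs of radius $1/q$. The differences are bounded by telescoping.
\end{proof}

The discriminant of the periodic approximant is given by Chambers' formula \cite{Ch}:
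\begin{equation}\label{eq:chambers}
t(E,\varphi):=\tr B_q^0(\varphi)=\Delta(E)-2\cos q\varphi,
\end{equation}
where $\Delta$ is a real monic polynomial of degree $q$. For real $\varphi$, the spectrum of $\widehat H^0_\varphi$ is $\{|t|\le2\lambda^q\}$. By Floquet theory, $\Delta$ has $q$ simple zeros $E_j\in[-4,4]$, and $|\Delta|\ge2$ at its critical points. For $|E|\le5$ and large $q$,
\begin{equation}\label{eq:laguerre}
(\log|\Delta|)''=\frac{\Delta\Delta''-(\Delta')^2}{\Delta^2}=-\sum_j(E-E_j)^{-2}\le-1 .
\end{equation}
Finally, $t$ is affine in each of the $q$ diagonal entries $w_a=E-2\cos(\varphi+2\pi ap/q)$. Differentiating the trace gives, for $a<a'<a+q$,
\begin{equation}\label{eq:minors}
\frac{\partial t}{\partial w_a}=Q_a:=P^0_{a+1,a+q-1},\qquad
\frac{\partial^2t}{\partial w_a\partial w_{a'}}=P^0_{a+1,a'-1}P^0_{a'+1,a+q-1}.
\end{equation}

\section{Separation of Tall Gaps}\label{sec:labels}

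The estimate in this section needs no assumption on $\alpha$. It plays the role of the lower bound on band lengths in \cite{FL}.

\begin{theorem}\label{t:labels}
There is $\kappa\in(0,\log\lambda^{-1}]$ such that, for all large $n$, every gap with $h_G>e^{-\kappa q}$ satisfies $x_G\equiv k\alpha\pmod1$ for some $|k|\le q/4$. In particular, the positions of these gaps are at least $1/(2q)$ apart.
\end{theorem}

We first record a standard estimate.

\begin{lemma}\label{l:product}
Fix $c>0$ and let $cq\le m\le q$. Consider the points $e^{i(\varphi+a\vartheta)}$ for $m$ consecutive integers $a$, where $\Im\varphi=o(1)$. If $|z|=1+o(1)$, then the product of the distances from $z$ to all of these points except a nearest one lies between $e^{-o(q)}$ and $e^{o(q)}$.
\end{lemma}

\begin{proof}
Fix a small $\rho>0$. By \eqref{eq:cf}, the arguments of the points are $\pi/q$-separated. Hence, once the nearest point is removed, replacing each distance $d$ by $\max(d,\rho)$ changes the logarithm of the product by $O(q\rho\log\rho^{-1})$. By unique ergodicity and the identity $\int_0^{2\pi}\log|1-e^{is}|\,ds=0$, the modified logarithm is $O(q\rho\log\rho^{-1})+o(q)$. Now let $\rho\to0$.
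\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:labels}]
Let $K\ge1$ be an integer depending only on $\lambda$, to be fixed below. Put $r=\lfloor q/(8K)\rfloor$ and $\kappa=(50K)^{-1}\log\lambda^{-1}$. The unbounded gaps have $k=0$. If $G$ is bounded and $h_G>e^{-\kappa q}$, choose $E\in G$ with $L(E)=\lambda^{r/5}$. Then $\dist(E,\Sigma)=o(1)$.

Call $\varphi$ \emph{singular} if
\[
|P_{a,a+10r-1}(E,\varphi)|\le\lambda^{r/2}\quad\text{for all }-9r\le a<-r .
\]
Take the solution from Lemma~\ref{l:bounded}, and translate it so that $|u_0|\ge\frac12\sup|u|$. By \eqref{eq:poisson} and Lemma~\ref{l:growth}, its phase $\varphi_1$ is singular. Since $E$ is real, so is $\varphi_2=\overline{\varphi_1}$.

We claim that no real $\varphi_3$ is singular. Write $P_{0,10r-1}(E,\varphi)=f(e^{i\varphi})$. The polynomial $z^{10r}f(z)$ has degree $20r$ and a unimodular leading coefficient, so $\max_{|z|=1}|f|\ge1$. Suppose $\varphi_3$ is singular, and interpolate this polynomial at the $24r$ nodes
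\[
e^{i(\varphi_j+a\vartheta)},\qquad j=1,2,3,\quad -9r\le a<-r .
\]
They lie on three circles whose mutual distances are at least $L(E)/2$. By Lemma~\ref{l:product}, on the unit circle each Lagrange basis polynomial has numerator $O^*(1)$, and its denominator has modulus at least $e^{-o(q)}L(E)^2$. Hence $1\le e^{o(q)}\lambda^{r/2}L(E)^{-2}=e^{o(q)}\lambda^{r/10}$, which is false for large $n$.

By the claim and \eqref{eq:poisson}, every solution at a real phase satisfies
\begin{equation}\label{eq:maxprinc}
|u_x|\le\lambda^{r/3}\max_{|y-x|\le10r}|u_y|\qquad\text{for all }x\in\Z .
\end{equation}
Let $M_\ell=\lambda^{-\ell}B_\ell(\varphi)$, and let $C_1=C_1(\lambda)$ bound $\|\lambda^{-1}B\|$ for real $\varphi$ and $|E|\le5$. Consider a solution for which $(u_0,u_{-1})$ is a unit vector. By \eqref{eq:maxprinc}, its maximum on $[0,\ell]$ is attained within $10r$ of an endpoint, so it is at most $C_1^{10r}\|M_\ell\|$. Iterating \eqref{eq:maxprinc} bounds the solution at two adjacent central sites by $\lambda^{\ell/60-r}C_1^{10r}\|M_\ell\|$. Two such solutions can have Wronskian one, so this bound is at least $1/2$. For a suitable $K=K(\lambda)$ we obtain
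\[
\|M_\ell(\varphi)\|\ge\lambda^{-\ell/100}\qquad\text{for all }\ell\ge Kr,\ \varphi\in\R .
\]

The most contracted directions of $M_\ell$ and $M_{\ell+1}$ make an angle $O(C_1^2\|M_\ell\|^{-2})$. Thus the most contracted direction of $M_{Kr}$ is uniformly close to the stable direction, and the two have the same degree. Up to sign, this degree is the winding number of the traceless part of $M_{Kr}^\top M_{Kr}$, viewed as a curve in $\R^2\setminus\{0\}$. That curve is a trigonometric polynomial of degree at most $2Kr\le q/4$, so its winding number has modulus at most $q/4$. The gap labeling theorem and \eqref{eq:cf} finish the proof.
\end{proof}

\section{Stability of Band Edges}\label{sec:edges}

Call $n$ \emph{resonant} if $q_{n+1}\ge e^{\kappa q_n/2}$. Throughout this section, $n$ is large and resonant, and
\[
\eps=e^{-\kappa q/100},\qquad\mathcal E=\{E\in\R:L(E)\le\eps^{50}\}.
\]
Then $|\eta|\le2\pi\eps^{50}$ and $\lambda^{q/2}\le\eps^{50}$. Lemma~\ref{l:growth} applies near $\mathcal E$, and every factor $e^{o(q)}$ is smaller than any fixed negative power of $\eps$.

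\begin{theorem}\label{t:edges}
There is a constant $C_0$ such that the following hold for all large resonant $n$.
\begin{enumerate}[{\rm(a)}]
\item If $h_G>\lambda^{3q/4}$, then $|x_G-j/q|\le\eps^3$ for some integer $j$.
\item For each $j$, at most one gap with $|x_G-j/q|\le\eps^3$ has $h_G>C_0\lambda^{q/2}/q$.
\end{enumerate}
\end{theorem}

A direct comparison with the frequency $p/q$ has an error of order $|\eta|$, which is too large to prove this. We use it only to localize the problem. Call a solution \emph{normalized} if $\sup|u|\le1$ and $|u_x|\ge1/3$ for some $|x|\le q$.

\begin{lemma}\label{l:coarse}
Let $E\in\mathcal E$.
\begin{enumerate}[{\rm(a)}]
\item There is a normalized solution at $(E,\varphi)$ with $\Im\varphi=L(E)$ and
\[
|\Delta(E)-2\cos(q\Re\varphi)|\le\eps^{48}.
\]
In particular, $|\Delta(E)|\le2+\eps^{48}$. If $|\Delta(E)-2\sigma|\le\eps^8$ with $\sigma=\pm1$, and $\varphi_*\in\{0,\pi/q\}$ satisfies $\cos q\varphi_*=\sigma$, we can arrange that $\varphi-\varphi_*=O(\eps^4)$.
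\item If $|\Delta(E)|\ge2-\eps^8$, then $|N(E)-j/q|\le\eps^3$, where $j$ is the number of zeros of $\Delta$ below $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the solution from Lemma~\ref{l:bounded} with $\sup|u|=1$, and put $U_x=(u_x,u_{x-1})$. Translate it so that $\|U_0\|\ge\frac12\sup_x\|U_x\|$. Then $\max(|u_0|,|u_{-1}|)\ge1/3$. By Lemma~\ref{l:growth},
\[
\lambda^q(U_q+U_{-q})=\bigl(B_q(\varphi)+\adj B_q(\varphi-\eta)\bigr)U_0=\bigl(t(E,\varphi)+O^*(|\eta|)\bigr)U_0 .
\]
So $t(E,\varphi)=O^*(\eps^{50})$, and the first claim follows from \eqref{eq:chambers}. Under the additional hypothesis, $\varphi$ is within $O(\eps^4)$ of $\varphi_*+\frac{2\pi}q\Z$. Since $p$ and $q$ are coprime, a further translation by some $s\in[0,q)$ brings $\varphi+s\vartheta$ within $O(\eps^4)$ of $\varphi_*$ modulo $2\pi$. The translated solution is still normalized.

(b) Cut $\Z$ into blocks of $\ell q$ sites, where $\ell=\lfloor\eps^{-20}\rfloor$. On a block with initial phase $\varphi'$, replace $\widehat H$ by $\widehat H^0_{\varphi'}$ with periodic boundary conditions. This is a perturbation of norm at most $\eps^{29}$ plus one of rank at most four per block. The new block has $\ell$ eigenvalues in each band of $\widehat H^0_{\varphi'}$.

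Suppose $|2\cos q\varphi'|\le2-3\eps^8$. Then each of the $q$ components of $\{|\Delta|\le2-2\eps^8\}$ contains one band and one zero of $\Delta$. These components are farther than $\eps^{29}$ from $E$, because $\Delta'=O^*(1)$ near $E$. So exactly $j\ell$ eigenvalues lie below $E\pm\eps^{29}$. The remaining phases form a set of measure $O(\eps^4)$, and the initial phases of the blocks are equidistributed. Hence $N(E)=j/q+O(\eps^4)$.
\end{proof}

To get exact equations, we eliminate all but one or two sites in each period. Let $x_-<x<x_+$, and suppose that $P_-=P_{x_-+1,x-1}$ and $P_+=P_{x+1,x_+-1}$ do not vanish. If $u$ satisfies the eigenvalue equation at all sites of $(x_-,x_+)$ other than $x$, then \eqref{eq:poisson} gives the Schur complement formula
\begin{equation}\label{eq:schur}
((E-\widehat H_\varphi)u)_x=\frac{P_{x_-+1,x_+-1}}{P_-P_+}\,u_x-\frac{\lambda^{x-x_-}}{P_-}\,u_{x_-}-\frac{\lambda^{x_+-x}}{P_+}\,u_{x_+}.
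\end{equation}
Translating the three sites by $q$ replaces $\varphi$ by $\varphi+\eta$. We write $\varphi_j=\varphi+j\eta$ and often suppress $E$. Below, $\mathcal D(\rho)$ denotes the complex bidisc of radius $\rho$ around a real point $(E_*,\varphi_*)$ with $\dist(E_*,\Sigma)=o(1)$.

\begin{lemma}\label{l:onesite}
Let $b\in\{1,5\}$, and suppose $|Q_a(E_*,\varphi_*)|\ge\eps^b$ for some $0\le a<q$. There are holomorphic functions $F$ and $\varrho$ on $\mathcal D(\eps^{b+1})$, real at real points, with
\[
F=t+O^*(\eps^{50-b}),\qquad\varrho=1+O^*(|\eta|\eps^{-b}),
\]
such that for each solution $u$ at $(E,\varphi)$ the sequence $v_j=u_{a+jq}$ satisfies
\begin{equation}\label{eq:onesite}
F(\varphi_j)v_j=\lambda^q\bigl[(v_{j+1}-v_j)-\varrho(\varphi_j)(v_j-v_{j-1})\bigr]
\end{equation}
whenever $(E,\varphi_j)\in\mathcal D(\eps^{b+1})$.

Suppose also that $u$ is normalized and $(E,\varphi)\in\mathcal D(\eps^{b+1}/4)$. Then for each $R\ge1$, the maximum of $|v_j|/\cosh(j/R)$ is positive and is attained at some $j_0=O(Rq)$. For $R=1$ we have $|F(\varphi_{j_0})|\le8\lambda^q$.
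\end{lemma}

\begin{proof}
Put $P=P_{a+1,a+q-1}$. On $\mathcal D(2\eps^{b+1})$ we have $P=(1+o(1))Q_a(E_*,\varphi_*)$. Define
\[
\varrho(\varphi)=\frac{P(\varphi)}{P(\varphi-\eta)},\qquad
F(\varphi)=\frac{P_{a-q+1,a+q-1}(\varphi)}{P(\varphi-\eta)}-\lambda^q(1+\varrho(\varphi)).
\]
Then \eqref{eq:onesite} is \eqref{eq:schur} for the sites $a+q\Z$, multiplied by $P(\varphi_j)$. The Cayley--Hamilton theorem gives $P^0_{a-q+1,a+q-1}=tQ_a$, so Lemma~\ref{l:growth} yields the estimates for $F$ and $\varrho$.

If $u$ is normalized, apply \eqref{eq:poisson} between consecutive sites of $a+q\Z$ to get $\max_{|j|\le2}|v_j|\ge\eps^{b+1}$. As $|v_j|\le1$ for all $j$, we have $\cosh(j_0/R)=O(\eps^{-b-1})$, and so $j_0=O(Rq)$. For $R=1$, insert $|v_{j_0\pm1}|\le e|v_{j_0}|$ into \eqref{eq:onesite}.
\end{proof}

We can now treat the interior of the bands.

\begin{lemma}\label{l:bulk}
If $E\in\mathcal E$ and $|\Delta(E)|\le2-\eps^8$, then $L(E)<\lambda^{3q/4}$.
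\end{lemma}

\begin{proof}
Take $\varphi$ from Lemma~\ref{l:coarse}(a), and let $(E_*,\varphi_*)=(E,\Re\varphi)$. At this point $|\partial_\varphi t|=2q|\sin q\varphi_*|\ge q\eps^4$. By \eqref{eq:minors}, some $|Q_a|$ is at least $\eps^4/2$, so Lemma~\ref{l:onesite} applies with $b=5$. By Cauchy's estimate, $\Re\partial_\varphi F$ has constant sign and modulus at least $\eps^4$ on $\mathcal D(\eps^6/2)$. Since $F$ is real at real points,
\[
\eps^4L(E)\le|\Im F(\varphi_{j_0})|\le8\lambda^q .
\]
As $\eps^{-4}\le\lambda^{-q/25}$, the lemma follows.
\end{proof}

The next lemma treats the band edges. Its error term contains no factor $e^{o(q)}$, and this is what makes the criterion in Theorem~\ref{t:main} exact.

\begin{lemma}\label{l:edge}
Let $\sigma=\pm1$, and let $E_*$ be real with $\dist(E_*,\Sigma)=o(1)$ and $|\Delta(E_*)-2\sigma|\le\eps^8$. On $I=[E_*-\eps^3,E_*+\eps^3]$ there is a real function $c$, within $\eps^{43}$ of $\sigma\Delta-2$ in the $C^2$ norm, with the following property. If $E\in I\cap\mathcal E$ and $|\Delta(E)-2\sigma|\le\eps^8$, then
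\begin{equation}\label{eq:edge}
\tfrac12\sqrt{c(E)_+}-C\lambda^{q/2}\le qL(E)\le2\sqrt{c(E)_+}+C\lambda^{q/2},
\end{equation}
where $c_+=\max(c,0)$ and $C$ is a constant.
\end{lemma}

\begin{proof}
Choose $\varphi_*\in\{0,\pi/q\}$ with $\cos q\varphi_*=\sigma$. Note that $t=O^*(\eps^2)$ on $\mathcal D(\eps^2)$.

\smallskip
\emph{Step 1: an effective discriminant.} We construct a holomorphic function $F$ on $\mathcal D(\eps^2)$, real at real points, with $|F-t|\le\eps^{48}$.

\emph{Case 1}: $|Q_a(E_*,\varphi_*)|\ge\eps$ for some $a$. Take $F$ from Lemma~\ref{l:onesite} with $b=1$.

\emph{Case 2}: $|Q_a(E_*,\varphi_*)|<\eps$ for all $a$. At the center we have $|\partial_\varphi^2t|=2q^2$. By \eqref{eq:minors}, there are $a<a'<a+q$ with $|P^0_{a+1,a'-1}P^0_{a'+1,a+q-1}|\ge1/3$ there. Put
\[
P_1=P_{a+1,a'-1},\quad P_2=P_{a'+1,a+q-1},\quad T_1=\frac{\lambda^{a'-a}}{P_1},\quad T_2=\frac{\lambda^{a+q-a'}}{P_2}.
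\]
On $\mathcal D(2\eps^2)$ we have $P_i^{\pm1}=O^*(1)$. Hence $P_i$ and $T_i$ are constant up to factors $1+o(1)$. For $v_j=u_{a+jq}$ and $w_j=u_{a'+jq}$, formula \eqref{eq:schur} gives
\begin{equation}\label{eq:twosite}
\begin{pmatrix}D_1&-T_1\\-T_1&D_2\end{pmatrix}(\varphi_j)\begin{pmatrix}v_j\\w_j\end{pmatrix}
=\begin{pmatrix}T_2(\varphi_{j-1})w_{j-1}\\T_2(\varphi_j)v_{j+1}\end{pmatrix},
\end{equation}
where
\[
D_1(\varphi)=\frac{P_{a'-q+1,a'-1}(\varphi)}{P_2(\varphi-\eta)P_1(\varphi)},\qquad
D_2(\varphi)=\frac{P_{a+1,a+q-1}(\varphi)}{P_1(\varphi)P_2(\varphi)} .
\]
By the hypothesis of Case 2, $D_i=O^*(\eps)$. The derivatives of $D_i$ of fixed order are $O^*(1)$.

Replacing $(a,a')$ by $(a',a+q)$ if necessary, we may assume $|T_2|\le(1+o(1))|T_1|$. Since $P_1P_2T_1T_2=\lambda^q$, we get $|P_1P_2T_2^2|\le(1+o(1))\lambda^q$.

For the frequency $p/q$, the discriminant $t$ is the determinant of the Floquet matrix of $E-\widehat H^0_\varphi$ with boundary phase $\pi/2$. Taking the Schur complement onto the sites $a,a'$ shows that $t=P_1P_2(D_1D_2-T_1^2-T_2^2)$, with all factors computed at the frequency $p/q$. By Lemma~\ref{l:growth}, it follows that
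\[
F:=P_1P_2(D_1D_2-T_1^2)=t+O^*(\eps^{50}).
\]
In particular, $F=O^*(\eps^2)$ and $T_1=O^*(\eps)$.

\smallskip
\emph{Step 2: normal form.} We have $\sigma t=\sigma\Delta(E)-2\cos q(\varphi-\varphi_*)$. By Cauchy's estimate, $\sigma\partial_\varphi^2F=2q^2(1+o(1))$ on $\mathcal D(\eps^2/2)$. In this bidisc, $F(E,\cdot)$ has a unique critical point $\varphi_c(E)=\varphi_*+O(\eps^{46})$. It is holomorphic in $E$ and real for real $E$. Put
\[
c(E)=\sigma F(E,\varphi_c(E))=\sigma\Delta(E)-2+O(\eps^{48}).
\]
The $C^2$ bound on $I$ follows from Cauchy's estimate. Taylor's formula at $\varphi_c$ gives, on $\mathcal D(2\eps^3)$,
\begin{equation}\label{eq:morse}
\sigma F(E,\varphi)=c(E)+\psi(E,\varphi)^2,\qquad\partial_\varphi\psi=q(1+o(1)),
\end{equation}
where $\psi$ is holomorphic and real at real points. For real $E$, therefore, $\Im\psi=q(1+o(1))\Im\varphi$.

\smallskip
\emph{Step 3: the bounded solution.} Let $E$ be as in the statement. Take $u$ and $\varphi=\varphi_*+O(\eps^4)$ from Lemma~\ref{l:coarse}(a). We claim that at some $\varphi_{j_0}$ with $j_0=O(q)$,
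\begin{equation}\label{eq:key}
|F|\le C(\lambda^{q/2}|\psi|+\lambda^q).
\end{equation}
In Case 1 this is contained in Lemma~\ref{l:onesite}.

In Case 2, let a prime denote $\partial_\varphi$. Since $D_i,T_1=O^*(\eps)$ and $T_1',T_1''=O^*(|T_1|)$, we have $F''=2P_1P_2D_1'D_2'+O^*(\eps)$. Thus $|P_1P_2D_1'D_2'|=q^2(1+o(1))$ on $\mathcal D(2\eps^3)$. It follows that $(D_i')^{\pm1}=O^*(1)$, and that $D_i'$ is constant there up to a factor $1+o(1)$. Let $\gamma_i=|D_i'(E_*,\varphi_*)|/q$, and rescale:
\[
\tilde v=\sqrt{\gamma_1}\,v,\qquad\tilde w=\sqrt{\gamma_2}\,w,\qquad\tilde D_i=D_i/\gamma_i,\qquad\tilde T_i=T_i/\sqrt{\gamma_1\gamma_2}.
\]
The system \eqref{eq:twosite} keeps its form, and $|P_1P_2|\gamma_1\gamma_2=1+o(1)$. Hence
\begin{gather*}
|\tilde D_i'|=q(1+o(1)),\qquad|F|=(1+o(1))|\tilde D_1\tilde D_2-\tilde T_1^2|,\\
|\tilde T_1\tilde T_2|\le2\lambda^q,\qquad|\tilde T_2|\le2\lambda^{q/2}.
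\end{gather*}
The second relation gives $\min_i|\tilde D_i|\le C(|F|^{1/2}+|\tilde T_1|)$. Differentiating the definition of $F$ once gives
\[
|\tilde D_1'\tilde D_2+\tilde D_1\tilde D_2'|\le2|F'|+O^*(|F|+|\tilde T_1|^2).
\]
Here $|F'|\le3q|\psi|$ by \eqref{eq:morse}. The last term is at most $|F|^{1/2}+|\tilde T_1|$, because $F$ and $\tilde T_1^2$ are $O^*(\eps^2)$. Consequently,
\[
\max_i|\tilde D_i|\le C(|\psi|+|F|^{1/2}+|\tilde T_1|).
\]

Put $m_j=\max(|\tilde v_j|,|\tilde w_j|)$, and let $j_0$ maximize $m_j/\cosh j$. As in Lemma~\ref{l:onesite}, formula \eqref{eq:poisson} gives $\max_{|j|\le3}m_j\ge e^{-o(q)}$, while $m_j=O^*(1)$ for all $j$. So $j_0=O(q)$ and $m_{j_0\pm1}\le e\,m_{j_0}$. Solving \eqref{eq:twosite} at $j_0$ by Cramer's rule, we find
\[
|F|\le C|\tilde T_2|\bigl(\max_i|\tilde D_i|+|\tilde T_1|\bigr)\le C\lambda^{q/2}(|\psi|+|F|^{1/2})+C\lambda^q .
\]
Absorbing the term with $|F|^{1/2}$ proves \eqref{eq:key}.

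\smallskip
\emph{Step 4: conclusion.} Let $\zeta^2=-c(E)$. Let $d_1\le d_2$ be the distances from $\psi(E,\varphi_{j_0})$ to the points $\pm\zeta$. Then $|F|=d_1d_2$ and $|\psi|\le d_2$. By \eqref{eq:key}, $d_1\le C\lambda^{q/2}+C\lambda^q/d_2$, so $d_1=O(\lambda^{q/2})$. Since $|\Im\zeta|=\sqrt{c(E)_+}$ and $\Im\psi=q(1+o(1))L(E)$, we obtain \eqref{eq:edge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:edges}]
(a) Choose $E\in G$ with $L(E)=\lambda^{3q/4}$. By Lemma~\ref{l:bulk}, $|\Delta(E)|>2-\eps^8$. Now apply Lemma~\ref{l:coarse}(b).

(b) Let $C_0=6C$, with $C$ from \eqref{eq:edge}, and put $Y=C_0\lambda^{q/2}/q$. For large $n$ we have $\lambda^{3q/4}\le Y\le\eps^{50}$. Suppose two gaps of height greater than $Y$ have positions within $\eps^3$ of $j/q$. We may assume that no other gap of height greater than $Y$ lies between them. Then there are $E_-<E_+$, one in each gap, such that $L(E_\pm)=Y$ and $L\le Y$ on $J=[E_-,E_+]$. The interval $J$ contains a point $E_0\in\Sigma$.

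By Lemma~\ref{l:bulk}, $|\Delta(E_\pm)|>2-\eps^8$. By Lemma~\ref{l:coarse}(b), $\Delta$ has no zero in $J$. So $\log|\Delta|$ is concave on $J$. Together with Lemma~\ref{l:coarse}(a), this gives $|\Delta-2\sigma|\le\eps^8$ on $J$ for some $\sigma=\pm1$. By \eqref{eq:laguerre}, $|J|\le4\eps^4$. Thus Lemma~\ref{l:edge}, with $E_*=E_-$, applies on all of $J$.

At a critical point of $c$ in $J$ we have $|\Delta'|\le\eps^{43}$, so \eqref{eq:laguerre} gives $\sigma\Delta''\le-1$, and hence $c''<0$. Therefore $c$ has no local minimum inside $J$, and $c(E_0)\ge\min c(E_\pm)$. By \eqref{eq:edge}, $\sqrt{c(E_\pm)_+}\ge\frac52C\lambda^{q/2}$. Applying \eqref{eq:edge} at $E_0$ now gives $L(E_0)>0$, which contradicts $E_0\in\Sigma$.
\end{proof}

\section{From Combs to Homogeneity}\label{sec:comb}

Since $L$ is the Green function of $\C\setminus\Sigma$, the function
\[
w(z)=\pi+i\int\log(z-E)\,dN(E)
\]
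maps the upper half-plane conformally onto the comb
\[
\Pi=\{0<\Re w<\pi,\ \Im w>0\}\setminus\bigcup_G\{\pi x_G+iy:0<y\le h_G\};
\]
see \cite{EY}. It extends continuously to $\R$, where it equals $\pi N+iL$. It sends $\Sigma$ to the base $[0,\pi]$ and each gap to its own slit. We count the two walls as slits of infinite height.

\begin{lemma}\label{l:comb}
Suppose there is $C\ge1$ such that, for every sufficiently short interval $I$,
\begin{equation}\label{eq:carleson}
\sideset{}{'}\sum_{x_G\in I}h_G\le C|I|,
\end{equation}
where the prime means that one largest term is omitted. Then $\Sigma$ is homogeneous.
\end{lemma}

\begin{proof}
Let $\omega(z)$ be the harmonic measure of $\Sigma$ in the upper half-plane. For $E\in\Sigma$ and $R>0$,
\[
\omega(E+i\delta)\le\frac{|\Sigma\cap(E-R\delta,E+R\delta)|}{\pi\delta}+\frac2{\pi R}.
\]
So it suffices to bound $\omega(E+i\delta)$ from below, uniformly for $E\in\Sigma$ and small $\delta$. Put $\zeta=w(E+i\delta)$ and $y=\Im\zeta$. Then $y\to0$ uniformly as $\delta\to0$. By conformal invariance, $\omega(E+i\delta)$ is the harmonic measure of the base of $\Pi$ seen from $\zeta$.

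We first show that $\dist(\zeta,\partial\Pi)\ge\gamma y$ for a constant $\gamma>0$. By \eqref{eq:carleson}, two slits of height at least $y/2$ are at least $y/(2C)$ apart. Hence at most one slit meets the open disc of radius $y/(4C)$ around $\zeta$. If this slit came within $\gamma y$ of $\zeta$, with $\gamma$ small in terms of $C$, then Beurling's projection theorem \cite[Chapter~III]{GM} would give it harmonic measure greater than $1/2$. But the corresponding gap lies on one side of $E$, so its harmonic measure from $E+i\delta$ is at most $1/2$.

Now let $J$ be the interval of length $\gamma y$ centered at $\Re\zeta$. The slits with feet in $J$ have height at most $y-\gamma y/2$. By \eqref{eq:carleson}, their total height is at most $C'|J|$ for a constant $C'$. Define
\[
f(s)=\sup_{\pi x_G\in J}\bigl(h_G-4C'|s-\pi x_G|\bigr)_+,\qquad s\in J,
\]
with $f=0$ if there are no such slits. This function is $4C'$-Lipschitz, and it vanishes on a set $A\subseteq J$ with $|A|\ge|J|/2$. The domain
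\[
\Omega=\{s+iv:s\in\operatorname{int}J,\ f(s)<v<y+\gamma y/2\}
\]
is contained in $\Pi$ and contains the disc of radius $\gamma y/2$ around $\zeta$. After scaling by $1/y$, it is a chord-arc domain whose constants depend only on $\gamma$ and $C'$.

By Lavrentiev's theorem \cite[Chapter~VII]{GM}, harmonic measure in such a domain is $A_\infty$-equivalent to arc length, with constants depending only on these data. So the harmonic measure of $A$ in $\Omega$, seen from $\zeta$, is bounded below. As $A$ lies in the base of $\Pi$, the maximum principle gives the same bound for $\omega(E+i\delta)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{sec:proof}

The implication (i)$\Rightarrow$(ii) is immediate from the definitions. For (iii)$\Rightarrow$(i), we carry out the step-by-step scheme of \cite{FL} in the comb:
\begin{itemize}
\item Theorems~\ref{t:labels} and \ref{t:edges} bound the number and the heights of the gaps that appear at each step.
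\item The length of a given interval selects the first step that matters. That step has a bounded cost, and the costs of the later steps are summable.
\item Lemma~\ref{l:comb} turns the total into homogeneity.
\end{itemize}

\begin{proof}[Proof of {\rm(iii)}$\Rightarrow${\rm(i)}]
Put
\[
Y_n=\begin{cases}C_0\lambda^{q_n/2}/q_n&\text{if $n$ is resonant,}\\ e^{-\kappa q_n}&\text{otherwise,}\end{cases}
\qquad\mathcal G_n=\{G:h_G>Y_n\}.
\]
By Theorems~\ref{t:labels} and \ref{t:edges}, the positions of the gaps in $\mathcal G_n$ are at least $1/(2q_n)$ apart for all large $n$. If $n$ is not resonant, then $q_{n+1}Y_n\le e^{-\kappa q_n/2}$. If $n$ is resonant, then $q_{n+1}Y_n\le C$ by (iii).

Let $I$ be a short interval, and choose $n$ with
\[
\frac1{2q_{n+1}}\le|I|<\frac1{2q_n}.
\]
At most one gap of $\mathcal G_n$ has its position in $I$. Since $Y_m\to0$, every gap outside $\mathcal G_n$ belongs to $\mathcal G_{m+1}\setminus\mathcal G_m$ for some $m\ge n$. Let $S_m$ be the total height of the gaps in $\mathcal G_{m+1}\setminus\mathcal G_m$ with positions in $I$. There are at most $2q_{m+1}|I|+1\le4q_{m+1}|I|$ of them, so
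\[
S_m\le4q_{m+1}Y_m|I| .
\]
Thus $S_n\le C|I|$, and $S_m\le4e^{-\kappa q_m/2}|I|$ if $m$ is not resonant.

Now let $m>n$ be resonant, and put $\eps_m=e^{-\kappa q_m/100}$. The gaps of height at most $\lambda^{3q_m/4}$ contribute at most
\[
4q_{m+1}\lambda^{3q_m/4}|I|\le Cq_m\lambda^{q_m/4}|I|
\]
to $S_m$. By Theorem~\ref{t:edges}(a), the others have positions within $\eps_m^3$ of fractions $j/q_m$. Since $|I|\ge1/(2q_m)$, only $O(q_m|I|)$ of these fractions are relevant. Near each of them there are at most $4\eps_m^3q_{m+1}+1\le5\eps_m^3q_{m+1}$ gaps of $\mathcal G_{m+1}$. Hence
\[
S_m\le Cq_m\bigl(\lambda^{q_m/4}+\eps_m^3\bigr)|I| .
\]
Summing over $m\ge n$ proves \eqref{eq:carleson}, and Lemma~\ref{l:comb} applies.
\end{proof}

When (iii) fails, we show that the top of the spectrum resembles the ground level of a harmonic oscillator. It is a cluster that is much narrower than the gap below it.

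\begin{proof}[Proof of {\rm(ii)}$\Rightarrow${\rm(iii)}]
Suppose (iii) fails, and put
\[
R=\Bigl(\frac{\lambda^{q/2}}{q|\eta|}\Bigr)^{1/2},\qquad s=\lambda^{q/2}q|\eta| .
\]
By \eqref{eq:cf}, we can pass to a subsequence of indices along which $R\to\infty$. These indices are eventually resonant, and we use the notation of Section~\ref{sec:edges}. Note that
\begin{equation}\label{eq:scales}
\lambda^q=sR^2,\qquad Rq|\eta|=\sqrt s\le\eps^{50}.
\end{equation}

Let $E_*$ be the largest solution of $\Delta=2$, and take $\sigma=1$ and $\varphi_*=0$. The energy $E_*$ lies in the spectrum of $\widehat H_0^0$. So $\dist(E_*,\Sigma)=o(1)$, by continuity of the spectrum in the frequency \cite{AvMS}. By \eqref{eq:minors},
\[
\sum_aQ_a(E_*,0)=\Delta'(E_*)=2\sum_j(E_*-E_j)^{-1}\ge q/4 .
\]
Hence $Q_a(E_*,0)\ge1/4$ for some $a$. We are therefore in Case 1 of the proof of Lemma~\ref{l:edge}, and \eqref{eq:onesite} and \eqref{eq:morse} are available.

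We have $|c(E_*)|\le\eps^{43}$, and $c'=(1+o(1))\Delta'(E_*)$ on $[E_*-\eps^3,E_*+\eps^3]$. For $0\le\mu\le3$ we may thus define $E(\mu)=E_*+O(\eps^{43})$ by $c(E(\mu))=-\mu s$. Lemma~\ref{l:coarse}(a) shows that $\max\Sigma\le E_*+\eps^{48}$. For real $E$ and $\varphi$, put $\xi_j=\psi(E,\varphi_j)/\sqrt s$. By \eqref{eq:morse} and \eqref{eq:scales},
\[
F(\varphi_j)=c(E)+s\xi_j^2,\qquad\xi_{j+1}-\xi_j=\pm\frac{1+o(1)}R,\qquad\varrho=1+o(1/R),
\]
where the sign is that of $\eta$.

\smallskip
\emph{Claim 1: $\max\Sigma>E(2)$.} Choose a real $g\in C_c^\infty(\R)$ with $\int(g'^2+\xi^2g^2)<2\int g^2$. Let $E=E(2)$, $\varphi=\varphi_c(E)$ and $v_j=g(\xi_j)$ for $|j|\le Rq$, with $v_j=0$ otherwise. Extend $u_{a+jq}=v_j$ to a finitely supported sequence $u$ that satisfies the eigenvalue equation at all other sites. Let $P=P_{a+1,a+q-1}$, which is positive and constant up to a factor $1+o(1)$ at the phases involved. By \eqref{eq:schur} and summation by parts,
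\begin{align*}
\langle u,(E-\widehat H_\varphi)u\rangle
&=\sum_j\frac{F(\varphi_j)v_j^2+\lambda^q(v_{j+1}-v_j)^2}{P(\varphi_j)}\\
&=\frac{sR}{P(\varphi)}\Bigl(\int\bigl(g'^2+(\xi^2-2)g^2\bigr)\,d\xi+o(1)\Bigr)<0 .
\end{align*}
This proves the claim.

\smallskip
\emph{Claim 2: if $E\in\Sigma$ and $E\ge E(5/2)$, then $\mu:=-c(E)/s=1+o(1)$.} We know that $\mu\le5/2$ and $E=E_*+O(\eps^{43})$. Lemma~\ref{l:coarse}(a) provides a normalized solution at a real phase $\varphi=O(\eps^4)$, and we may take this solution to be real. Let $j_0=O(Rq)$ maximize $|v_j|/\cosh(j/R)$, as in Lemma~\ref{l:onesite}, and rescale so that $v_{j_0}=1$. Then
\begin{equation}\label{eq:weight}
|v_j|\le\frac{\cosh(j/R)}{\cosh(j_0/R)}\le e^{|j-j_0|/R}.
\end{equation}
By \eqref{eq:scales}, the phases $\varphi_j$ with $j=O(Rq)$ stay in the region where \eqref{eq:onesite} and \eqref{eq:morse} hold. There \eqref{eq:onesite} reads
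\begin{equation}\label{eq:osc}
R^2\bigl[(v_{j+1}-v_j)-(1+o(1/R))(v_j-v_{j-1})\bigr]=(\xi_j^2-\mu)v_j .
\end{equation}
At $j=j_0$, the first inequality in \eqref{eq:weight} bounds the left side from above by $1+o(1)$. So $\mu$ and $\xi_{j_0}$ are bounded.

Consider any sequence of indices and of such energies, and pass to a subsequence on which $\mu\to\mu_\infty$ and $\xi_{j_0}\to\xi_\infty$. By \eqref{eq:weight}, \eqref{eq:osc} and the discrete Gronwall inequality, the difference quotients $R(v_{j+1}-v_j)$ are bounded when $(j-j_0)/R$ is bounded. By the Arzel\`a--Ascoli theorem, a subsequence of the piecewise linear interpolants of $\xi_j\mapsto v_j$ converges locally uniformly. By \eqref{eq:osc} and \eqref{eq:weight}, the limit $f$ satisfies
\[
-f''+\xi^2f=\mu_\infty f,\qquad f(\xi_\infty)=1,\qquad|f(\xi)|\le e^{|\xi-\xi_\infty|}.
\]
A solution of this equation that is not square integrable grows faster than every exponential in at least one direction. So $f$ is an eigenfunction of the harmonic oscillator, and $\mu_\infty\in\{1,3,5,\dots\}$. Since $\mu_\infty\le5/2$, we get $\mu_\infty=1$. This proves the claim.

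\smallskip
Put $\delta=s/\Delta'(E_*)$, which tends to zero. By the two claims, $\max\Sigma=E(1)+o(\delta)$. Moreover, every point of $\Sigma$ above $E(5/2)=E(1)-(\frac32+o(1))\delta$ lies within $o(\delta)$ of $E(1)$. Hence every point of $\Sigma$ within distance $\delta$ of $\max\Sigma$ is within distance $o(\delta)$ of it. So $\Sigma$ is not uniformly perfect.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Av} A.\ Avila, Global theory of one-frequency Schr\"odinger operators, \textit{Acta Math.} \textbf{215} (2015), 1--54.

\bibitem{AJ} A.\ Avila, S.\ Jitomirskaya, The Ten Martini Problem, \textit{Ann.\ of Math.} \textbf{170} (2009), 303--342.

\bibitem{AK} A.\ Avila, R.\ Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, \textit{Ann.\ of Math.} \textbf{164} (2006), 911--940.

\bibitem{ALSZ} A.\ Avila, Y.\ Last, M.\ Shamis, Q.\ Zhou, On the abominable properties of the almost Mathieu operator with well approximated frequencies, \textit{Duke Math.\ J.} \textbf{173} (2024); arXiv:2110.07974.

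\bibitem{AvMS} J.\ Avron, P.\ van Mouche, B.\ Simon, On the measure of the spectrum for the almost Mathieu operator, \textit{Comm.\ Math.\ Phys.} \textbf{132} (1990), 103--118.

\bibitem{AS} J.\ Avron, B.\ Simon, Almost periodic Schr\"odinger operators II. The integrated density of states, \textit{Duke Math.\ J.} \textbf{50} (1983), 369--391.

\bibitem{BJ} J.\ Bourgain, S.\ Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, \textit{J.\ Stat.\ Phys.} \textbf{108} (2002), 1203--1218.

\bibitem{Ca} L.\ Carleson, On $H^\infty$ in multiply connected domains, in \textit{Conference on Harmonic Analysis in Honor of Antoni Zygmund}, Wadsworth, 1983, 349--372.

\bibitem{Ch} W.\ G.\ Chambers, Linear-network model for magnetic breakdown in two dimensions, \textit{Phys.\ Rev.} \textbf{140} (1965), A135--A143.

\bibitem{DFLY} D.\ Damanik, J.\ Fillman, M.\ Lukic, W.\ Yessen, Characterizations of uniform hyperbolicity and spectra of CMV matrices, \textit{Discrete Contin.\ Dyn.\ Syst.\ Ser.\ S} \textbf{9} (2016), 1009--1023.

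\bibitem{DGL} D.\ Damanik, M.\ Goldstein, M.\ Lukic, The spectrum of a Schr\"odinger operator with small quasi-periodic potential is homogeneous, \textit{J.\ Spectr.\ Theory} \textbf{6} (2016), 415--427.

\bibitem{DGSV} D.\ Damanik, M.\ Goldstein, W.\ Schlag, M.\ Voda, Homogeneity of the spectrum for quasi-periodic Schr\"odinger operators, \textit{J.\ Eur.\ Math.\ Soc.} \textbf{20} (2018), 3073--3111.

\bibitem{EY} A.\ Eremenko, P.\ Yuditskii, Comb functions, \textit{Contemp.\ Math.} \textbf{578} (2012), 99--118.

\bibitem{FL} J.\ Fillman, M.\ Lukic, Spectral homogeneity of limit-periodic Schr\"odinger operators, \textit{J.\ Spectr.\ Theory} \textbf{7} (2017), 387--406.

\bibitem{Fu} A.\ Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \textit{Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} \textbf{33} (1997), 797--815.

\bibitem{GM} J.\ Garnett, D.\ Marshall, \textit{Harmonic Measure}, Cambridge University Press, 2005.

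\bibitem{Go} A.\ Ya.\ Gordon, The point spectrum of the one-dimensional Schr\"odinger operator, \textit{Uspekhi Mat.\ Nauk} \textbf{31} (1976), 257--258.

\bibitem{HS} R.\ Han, W.\ Schlag, H\"older continuity of the integrated density of states for Liouville frequencies, arXiv:2408.15962.

\bibitem{HSj} B.\ Helffer, J.\ Sj\"ostrand, Analyse semi-classique pour l'\'equation de Harper II, \textit{M\'em.\ Soc.\ Math.\ France} \textbf{40} (1990).

\bibitem{Ji} S.\ Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, \textit{Ann.\ of Math.} \textbf{150} (1999), 1159--1175.

\bibitem{Jo} R.\ Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, \textit{J.\ Differential Equations} \textbf{61} (1986), 54--78.

\bibitem{JM} P.\ Jones, D.\ Marshall, Critical points of Green's function, harmonic measure, and the corona problem, \textit{Ark.\ Mat.} \textbf{23} (1985), 281--314.

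\bibitem{LYZZ} M.\ Leguil, J.\ You, Z.\ Zhao, Q.\ Zhou, Asymptotics of spectral gaps of quasi-periodic Schr\"odinger operators, \textit{Camb.\ J.\ Math.} \textbf{12} (2024).

\bibitem{Liu25} W.\ Liu, Small denominators and large numerators of quasiperiodic Schr\"odinger operators, \textit{Peking Math.\ J.} (2025).

\bibitem{Liu26} W.\ Liu, A doubled Gordon threshold for palindromic quasiperiodic Schr\"odinger operators, arXiv:2607.24188.

\bibitem{LS} W.\ Liu, Y.\ Shi, Upper bounds on the spectral gaps of quasi-periodic Schr\"odinger operators with Liouville frequencies, \textit{J.\ Spectr.\ Theory} \textbf{9} (2019), 1223--1248.

\bibitem{SY} M.\ Sodin, P.\ Yuditskii, Almost periodic Jacobi matrices with homogeneous spectrum, infinite-dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions, \textit{J.\ Geom.\ Anal.} \textbf{7} (1997), 387--435.

\end{thebibliography}

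\end{document}
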